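\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\G{{\mathfrak G}}
\def\OC{{\mathcal O}}
\def\EC{{\mathcal E}}
\def\LC{{\mathcal L}}
\def\NC{{\mathcal N}}
\def\Bir{\mathrm{Bir}}
\def\Aut{\mathrm{Aut}}
\def\NS{\mathrm{NS}}
\def\GL{\mathrm{GL}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Theta groups and birational automorphisms]{Theta groups and finite groups of birational automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to bounded index and bounded kernel, the finite groups of birational automorphisms of a product of an abelian and a rational variety: they are the finite subgroups of fibre products of theta groups. We find all primes $p$ for which this description is exact for $p$-groups. The same groups account for the finite groups of birational automorphisms of an arbitrary variety. As an application, for $m\ge 3$ the least dimension of a variety with faithful birational actions of all finite nilpotent groups of class at most two and rank at most $m$ is $2m-1$.
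\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic zero. Varieties are irreducible, $k(X)$ is the function field of $X$, and $\Bir(X)$ is its group of birational automorphisms. The N\'eron--Severi group of an abelian variety $A$ is denoted by $\NS(A)$ and its rank by $\rho(A)$. A finite group has {\sl rank} at most $m$ if each of its subgroups is generated by $m$ elements. A group is {\sl Jordan} \cite{Popov} if its finite subgroups have commutative subgroups of bounded index.

Zarhin \cite{Zarhin} proved that $\Bir(A\times Z)$ is not Jordan when $A$ is an abelian variety and $Z$ is a rational variety, both of positive dimension. He did so by embedding Mumford's theta groups in it. Prokhorov and Shramov \cite{PS18} then classified the threefolds $X$ with non-Jordan $\Bir(X)$. In arbitrary dimension, building on \cite{PS14,PS16,Birkar}, Guld \cite{Guld} showed that the finite subgroups of $\Bir(X)$ have subgroups of bounded index that are nilpotent of class at most two. In the other direction, Szab\'o \cite{Szabo} embedded all finite nilpotent groups of class at most two and rank at most $m$ in $\Bir(A\times Z)$ for certain products of dimension $m\lfloor m/2\rfloor+m$. In \cite[Sect. 1.1]{Szabo} he records the question of which products $A\times Z$ have this property.

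These results do not say which groups of class two act on a given variety. Our aim is to show that Zarhin's construction produces essentially all of them.

\begin{defn}
Let $L$ be a line bundle, not necessarily ample, on an abelian variety $A$. Its {\sl theta group} $\G(L)$ consists of the automorphisms of the total space of $L$ that cover a translation of $A$ and are linear on the fibres. Put
$$\G(L_1,\dots,L_r)=\G(L_1)\times_{A(k)}\dots\times_{A(k)}\G(L_r),$$
which means $A(k)$ if $r=0$. We denote by $\Theta_r(A)$ the class of finite groups that embed in $\G(L_1,\dots,L_r)$ for some line bundles $L_1,\dots,L_r$ on $A$.
\end{defn}

The groups in $\Theta_r(A)$ are nilpotent of class at most two. Membership in $\Theta_r(A)$ is a question of linear algebra about $\NS(A)$; see Lemma \ref{criterion}.

\begin{thm}\label{product}
Let $A$ be an abelian variety of dimension $g$ and $Z$ a rational variety of dimension $r$.
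\begin{itemize}
\item[(i)] Every group in $\Theta_r(A)$ embeds in $\Bir(A\times Z)$.
\item[(ii)] There is a constant $C=C(g,r)$ such that every finite subgroup of $\Bir(A\times Z)$ has a subgroup of index at most $C$ whose quotient by a normal subgroup of order at most $C$ lies in $\Theta_r(A)$.
\item[(iii)] Let $p$ be a prime. The finite $p$-subgroups of $\Bir(A\times Z)$ are, up to isomorphism, exactly the $p$-groups in $\Theta_r(A)$ if and only if $p>r+1$ and the algebraic group $A$ has no automorphism of order $p$. In particular, this holds for all $p>\max(r+1,2g+1)$.
\end{itemize}
\end{thm}

Neither error term in (ii) can be dropped. Dihedral groups show this for the index, and we show it for the normal subgroup in Section \ref{example}.

Theorem \ref{product} follows from a statement about an arbitrary variety $X$. Let $X\dashrightarrow B$ be the maximal rationally connected fibration. It is $\Bir(X)$-equivariant, and $B$ is not uniruled \cite{GHS}. We take for $B$ a $\Q$-factorial quasi-minimal model \cite[Sect. 4]{PS14} and put
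$$A_X=\Aut^0(B),\qquad r_X=\dim X-\dim B.$$
Then $A_X$ is an abelian variety and $\dim A_X+r_X\le\dim X$. There is a constant $b(B)$ such that every finite subgroup of $\Bir(B)$ meets $A_X(k)$ in a subgroup of index at most $b(B)$; see \cite[Lemma 2.6]{Xu18}, which rests on \cite{PS14}.

\begin{thm}\label{main}
Let $X$ be a variety, $A=A_X$ and $r=r_X$. There is a constant $C$, depending only on $r$, $\dim A$ and $b(B)$, such that every finite subgroup $G\subset\Bir(X)$ has the following properties.
\begin{itemize}
\item[(a)] $G$ has a subgroup of index at most $C$ whose quotient by a normal subgroup of order at most $C$ lies in $\Theta_r(A)$.
\item[(b)] $G$ has a subgroup of index at most $C$ that lies in $\Theta_r(A/\Phi)$, where $\Phi\subset A(k)$ is a subgroup of order at most $C$.
\item[(c)] If $G$ is a $p$-group with $p>r+1$ and its image in $\Bir(B)$ is contained in $A(k)$, then $G$ lies in $\Theta_r(A)$.
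\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{product} (modulo Theorem \ref{main})]
The group $\G(L_1,\dots,L_r)$ acts faithfully on the total space of $L_1\oplus\dots\oplus L_r$, which is birational to $A\times Z$. This is the construction of \cite{Zarhin}, and it gives (i).

For $X=A\times Z$ we take $B=A$. The quotient $\Bir(A)/A(k)$ is the automorphism group of the algebraic group $A$ and embeds in $\GL_{2g}(\Z)$. Its finite subgroups therefore have order bounded in terms of $g$, and it has no element of prime order $p>2g+1$. So (a) gives (ii), and (c) gives the sufficiency in (iii).

If $p\le r+1$, let $T$ be the torus $\mathbb{G}_m^p/\mathbb{G}_m$ of dimension $p-1\le r$, and let $\sigma$ be the cyclic shift. If $A$ has an automorphism $\sigma$ of order $p$, let $T=A$. In both cases $\Bir(A\times Z)$ contains the $p$-groups $T[p^n]\rtimes\langle\sigma\rangle$. The endomorphism $(\sigma-1)^2$ of $T$ is nonzero, so it does not kill $T[p^n]$ for large $n$. These groups then have class greater than two.
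\end{proof}

Part (b) contains Guld's theorem. The new information is that the commutators come from $\NS(A_X)$. Together with a new embedding, this allows us to replace Szab\'o's quadratic dimension by the optimal one.

\begin{thm}\label{dimension}
Let $E$ be any elliptic curve.
\begin{itemize}
\item[(i)] Let $m\ge3$. Every finite nilpotent group of class at most two and rank at most $m$ embeds in $\Bir(E^{m-1}\times\P^m)$. If all these groups embed in $\Bir(X)$, then
$$\dim A_X\ge m-1,\qquad r_X\ge m,\qquad \rho(A_X)\ge m.$$
Thus the least possible dimension of $X$ is $2m-1$.
\item[(ii)] Let $m\ge2$. Every finite nilpotent group of class at most two with $m$ generators embeds in $\Bir(E^{m-1}\times\P^{m(m-1)/2})$. No variety of smaller dimension has this property.
\end{itemize}
\end{thm}

For $A=E^g$ and $m\ge 3$ this answers the question in \cite{Szabo}: the condition is that $g\ge m-1$ and $\dim Z\ge m$. It also shows that an abelian variety with $\rho(A)<m$ never works, whatever its dimension. We do not classify the varieties with non-Jordan $\Bir(X)$. Our constant $C$ is not explicit, since it depends on the boundedness of Fano varieties.

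Section \ref{theta} gives two ways of mapping a finite group to a theta group. We prove parts (a) and (b) of Theorem \ref{main} in Section \ref{valuations}, part (c) in Section \ref{pgroups}, and Theorem \ref{dimension} in Section \ref{nilpotent}. Section \ref{example} contains the example mentioned above.

\section{Finite subgroups of theta groups}\label{theta}

Let $L$ be a line bundle on an abelian variety $A$ of dimension $g$. The group $\G(L)$ is a central extension by $k^*$ of the group $H(L)$ of translations that preserve the isomorphism class of $L$. Its commutator is an alternating pairing $e^L:H(L)\times H(L)\to k^*$. We use the following standard facts; see \cite[Sect. 1]{Mumford66}, \cite[Sect. 23]{MumfordAV} and \cite[Ch. 2 and 6]{BL}.

\begin{itemize}
\item[(T1)] $H(L)$ and $e^L$ depend only on the class of $L$ in $\NS(A)$. On $H(L)\cap H(M)$ we have $e^{L\otimes M}=e^Le^M$.
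\item[(T2)] Let $\Phi\subset H\subset H(L)$ be finite subgroups with $e^L(\Phi,H)=1$. Then $L$ descends to a line bundle $L'$ on $A/\Phi$ with $H/\Phi\subset H(L')$, and $e^{L'}$ pulls back to $e^L$ on $H$.
\item[(T3)] The torsion subgroup of $A(k)$ can be written as $(\Lambda\otimes\Q)/\Lambda$, with $\Lambda\cong\Z^{2g}$, so that the first Chern class of $L$ is an integral alternating form $\omega_L$ on $\Lambda$. A torsion point $x$ lies in $H(L)$ if and only if $\omega_L(x,\Lambda)\subset\Z$. Under a fixed identification of the roots of unity with $\Q/\Z$, we have $e^L(x,y)=\omega_L(x,y)\bmod\Z$ for torsion points $x,y\in H(L)$.
\end{itemize}

Over $\C$, the lattice in (T3) is $H_1(A,\Z)$. In general we descend $A$ to an algebraically closed field that embeds in $\C$; this changes neither the torsion points nor $\NS(A)$.

\begin{lem}\label{criterion}
A finite group $G$ lies in $\Theta_r(A)$ if and only if there are a homomorphism $\pi:G\to A(k)$ with central kernel $N$, an embedding $(\xi_1,\dots,\xi_r):N\hookrightarrow(k^*)^r$, and line bundles $L_1,\dots,L_r$ with $\pi(G)\subset H(L_i)$ and
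$$\xi_i([\sigma,\tau])=e^{L_i}(\pi\sigma,\pi\tau)\qquad\text{for all }\sigma,\tau\in G.$$
In this case $G$ has an embedding in $\G(L_1,\dots,L_r)$ that lifts $\pi$.
\end{lem}

\begin{proof}
The conditions are clearly necessary. Since $k^*$ is divisible, a central extension of a finite commutative group by $k^*$ is determined by its commutator pairing. So if the conditions hold, the pushout of $G$ along $\xi_i$ is isomorphic, as an extension, to the preimage of $\pi(G)$ in $\G(L_i)$. We get homomorphisms $G\to\G(L_i)$ that lift $\pi$ and restrict to $\xi_i$ on $N$. Their product is injective.
\end{proof}

If $G$ acts on a field $K$, a {\sl cocycle} is a map $c:G\to K^*$ with $c(\sigma\tau)=c(\sigma)\,\sigma(c(\tau))$. On the kernel of the action it is a character.

\begin{lem}\label{cocycle}
Let $A$ act on a variety $B$, and let a finite group $G$ act on $B$ through a homomorphism $\pi:G\to A(k)$ with kernel $N$. Let $c_1,\dots,c_r:G\to k(B)^*$ be cocycles. Then there are line bundles $L_i$ on $A$ and a homomorphism $G\to\G(L_1,\dots,L_r)$ that lifts $\pi$ and equals $(c_1,\dots,c_r)$ on $N$.
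\end{lem}

\begin{proof}
Choose a point of $B$ at which all the functions $c_i(\sigma)$ are regular and nonzero. Pulling back along its orbit map, we may assume that $B=A$, with the action by translations. The rule $\sigma*f=c_i(\sigma)\sigma(f)$ is a semilinear action of $G$ on $k(A)$. It preserves the sheaf of fractional ideals generated by the functions $\tau*1$, $\tau\in G$. So it preserves the reflexive hull $L_i$ of this sheaf, which is invertible because $A$ is smooth. Thus $G$ acts on $L_i$ over $\pi$, and $N$ acts by the character $c_i$.
\end{proof}

\section{Invariant valuations}\label{valuations}

In this section and the next, $K\subset F$ are finitely generated fields over $k$, and a finite group $G$ acts on $F$ by $k$-automorphisms preserving $K$. The action on $K$ need not be trivial. We call $F/K$ {\sl rationally connected} if $F$ is the function field of a smooth projective geometrically rationally connected $K$-variety. Every subextension $F'/K$ is then rationally connected as well.

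Let $r$ be the transcendence degree of $F/K$. We call a valuation $v$ of $F$ {\sl full} over $K$ if it is trivial on $K$ and its value group has rational rank $r$. Valuations are taken up to equivalence. By Abhyankar's theorem \cite[Ch. VI, \S10.3]{Bourbaki}, the value group of a full valuation is isomorphic to $\Z^r$ as a group, and its residue field $\kappa(v)$ is finite over $K$. We define its {\sl weight} by
$$w(v)=\#(G\cdot v)\cdot[\kappa(v):K].$$

\begin{prop}\label{weight}
If $F/K$ is rationally connected, then $F$ has a full valuation over $K$ whose weight is bounded in terms of $r$.
\end{prop}

Like \cite{PS16} and \cite{Guld}, we use the minimal model program, the boundedness of Fano varieties and Jordan's theorem. Valuations take the place of the invariant subvarieties used there, in the spirit of the going-down argument of Koll\'ar and Szab\'o \cite[Appendix]{RY}. We need three properties of the weight.

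\begin{itemize}
\item[(V1)] If $K\subset F'\subset F$ is $G$-stable and $v$ is full, then $v|_{F'}$ is full and has weight at most $w(v)$.
\item[(V2)] If the action extends to an extension of $F$ of degree $d$, then every extension of a full valuation $v$ to this field is full and has weight at most $d\,w(v)$.
\item[(V3)] Let $K\subset F'\subset F$ be $G$-stable, and let $v_1$, $v_2$ be full valuations of $F/F'$ and $F'/K$. Then $F/K$ has a full valuation of weight at most $w(v_1)w(v_2)$.
\end{itemize}

Property (V1) follows from Abhyankar's inequality applied to $F/F'$ and $F'/K$. Property (V2) holds because the residue degrees of the extensions of $v$ add up to at most $d$. For (V3), let $G_1$ be the stabilizer of $v_1$. By (V2), an extension of $v_2$ to $\kappa(v_1)$ has weight at most $[\kappa(v_1):F']\,w(v_2)$ with respect to $G_1$. Its composite with $v_1$ is the required valuation.

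\begin{lem}\label{linear}
Let $G$ act semilinearly on an $n$-dimensional $K$-vector space $U$, and let $F$ be the fraction field of the symmetric algebra of $U$. Then $F/K$ has a full valuation whose weight is bounded in terms of $n$.
\end{lem}

\begin{proof}
We may assume that $G$ acts faithfully on $F$, and we may pass to subgroups of bounded index. The kernel $N$ of the action on $K$ is a subgroup of $\GL(U)$. By Jordan's theorem and \cite[Theorem 1.41]{Isaacs}, it has a commutative characteristic subgroup $N_0$ of bounded index. Write $U=\bigoplus U_\xi$ according to the characters $\xi:N_0\to k^*$. The group $G$ permutes the summands. After passing to a subgroup of index at most $n!$ that contains $N_0$, we may assume that it preserves each of them. Put $j=[N:N_0]$.

Let $Y$ be the product of the varieties of complete flags in the spaces $U_\xi$, and let $\LC$ be its anticanonical bundle, which is very ample. Both $\delta=\dim Y$ and $\deg\LC$ are bounded. The group $G/N_0$ acts semilinearly on $Y$ and on $\LC$. Products of the form $\prod_{\nu\in N/N_0}\nu(s)$, where $s\in H^0(Y,\LC)$, show that $H^0(Y,\LC^j)^N$ has no base points. Since $G/N$ acts faithfully on $K$, this space is spanned over $K$ by $G$-invariant sections, by Galois descent. Hence $\delta$ general invariant sections cut out a nonempty finite $G$-stable scheme of degree $j^\delta\deg\LC$.

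Choose a point of this scheme, with stabilizer $G_1$ and residue field $K_1$. Then $[G:G_1][K_1:K]$ is bounded. The tautological flags at this point give a $G_1$-stable complete flag in $U\otimes_KK_1$. Averaging of projections splits it into $G_1$-stable lines $K_1u_1,\dots,K_1u_n$. The lexicographic valuation of $K_1(u_1,\dots,u_n)$ is $G_1$-invariant and has value group $\Z^n$ and residue field $K_1$. Its restriction to $F$ is full, of weight at most $[G:G_1][K_1:K]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weight}]
We use induction on $r$, the case $r=0$ being trivial. Realize $F/K$ by an equivariant morphism of smooth projective $G$-varieties over $k$, and run the relative $G$-equivariant minimal model program \cite[Corollary 1.3.3]{BCHM}; see also \cite[Sects. 2.4 and 2.5]{Guld}. It ends with a Mori fibre space. So there is a $G$-stable field $K\subset F'\subset F$ such that $F$ is the function field of a terminal Fano variety $V$ of positive dimension over $F'$, on which $G$ acts semilinearly. The induction hypothesis applies to $F'/K$. By (V3) it remains to treat $F/F'$, so we may assume that $F=K(V)$ and $\dim V=r$.

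Terminal Fano varieties of dimension $r$ form a bounded family \cite[Theorem 1.1]{Birkar}. So some multiple of $-K_V$ is very ample, with degree $d$ and space of sections $U$ such that $d$ and $\dim U$ are bounded in terms of $r$. The group $G$ acts semilinearly on $U$ and on
$$V'=\{(x,s_1,\dots,s_r)\in V\times U^r\mid s_1(x)=\dots=s_r(x)=0\}.$$
The variety $V'$ is a vector bundle over $V$, and $V'\to U^r$ is dominant and generically finite of degree $d$. By Lemma \ref{linear}, $K(U^r)$ has a full valuation of bounded weight. We extend it to $K(V')$ by (V2) and restrict it to $K(V)$ by (V1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a) and (b)]
Put $F=k(X)$ and $K=k(B)$. After passing to a subgroup of bounded index, we may assume that $G$ acts on $B$ through a homomorphism $\pi:G\to A(k)$ and fixes a full valuation $v$ whose residue field $\kappa$ has bounded degree $d$ over $K$. Let $I\subset N$ be the kernels of the actions of $G$ on $\kappa$ and on $K$. The order of $N/I$ divides $d$.

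A finite group of automorphisms of an ordered group is trivial, so $v(\sigma f)=v(f)$ for all $\sigma\in G$ and $f\in F^*$. Choose $t_1,\dots,t_r\in F^*$ whose values form a basis of the value group. Let $u_i(\sigma)\in\kappa^*$ be the residue of $\sigma(t_i)/t_i$. Each $u_i$ is a cocycle, and it restricts to a character $\xi_i:I\to k^*$.

The map $(\xi_1,\dots,\xi_r)$ is injective. Indeed, every $f\in F^*$ is a unit times a monomial in the $t_i$. So if $\sigma$ is in the kernel, then $\sigma(f)/f$ has residue $1$ for all $f$. Hence $1$ is the only eigenvalue of $\sigma$ on $F$, and $\sigma=1$. The cocycle identity gives $\xi_i(\sigma\nu\sigma^{-1})=\xi_i(\nu)$ for $\sigma\in G$ and $\nu\in I$. Therefore $I$ is central in $G$.

Apply Lemma \ref{cocycle} to the cocycles $\mathrm{Norm}_{\kappa/K}\circ u_i$. We get a homomorphism
$$\varphi:G\to\G(L_1,\dots,L_r)$$
that lifts $\pi$ and equals $(\xi_1^d,\dots,\xi_r^d)$ on $I$. Its kernel lies in $N$ and meets $I$ in at most $d^r$ elements. So the kernel has order at most $d^{r+1}$, which proves (a).

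For (b), replace $G$ by the centralizer of $N/I$, which contains $I$ and has index at most $d!$. Put $Q=G/I$, $H=\pi(G)$ and $n=2d^2$. Now $N/I$ is central in $Q$, contains all commutators, and is killed by $d$. Hence $q\mapsto q^{2d}$ and $q\mapsto q^n$ are endomorphisms of $Q$ that kill $N/I$ and have central image. The second one induces a homomorphism $\psi:H\to Q$. Its composite with $Q\to H$ is multiplication by $n$, so its kernel $\Phi$ is contained in $A[n]$. Let $G_0$ be the preimage of $\psi(H)$ in $G$. It has bounded index $[N:I]\cdot\#\Phi$, and
$$G_0/I\cong H/\Phi,\qquad \sigma^nI\mapsto\pi(\sigma)+\Phi.$$

For $\sigma,\tau\in G$ the commutator $[\sigma^{2d},\tau^{2d}]$ lies in the central subgroup $I$. Using $\varphi$, we get
$$\xi_i([\sigma^n,\tau^n])=\xi_i([\sigma^{2d},\tau^{2d}])^{d^2}=e^{L_i}(\pi\sigma,\pi\tau)^{4d^3}.$$
By (T1), the right side is the pairing of the line bundle $L_i^{4d^3}$. The left side equals $1$ if $\pi(\sigma)\in\Phi$, because then $\sigma^n\in I$. So by (T2) these bundles and their pairings descend to $A/\Phi$. Lemma \ref{criterion} now shows that $G_0$ lies in $\Theta_r(A/\Phi)$.
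\end{proof}

\section{Finite $p$-groups}\label{pgroups}

Here we assume that $F/K$ is rationally connected of transcendence degree $r$, that $G$ is a $p$-group acting faithfully on $F$, and that $p>r+1$. Let $N$ be the kernel of the action on $K$. By a theorem of Xu \cite{Xu20}, based on work of Haution \cite{Haution}, a $p$-group acting faithfully on a rationally connected variety of dimension $r<p-1$ is commutative of rank at most $r$. This applies to $N$. As in \cite{Haution}, we work with Euler characteristics modulo $p$; the minimal model program is not needed.

\begin{lem}\label{central}
The subgroup $N$ is central in $G$.
\end{lem}

\begin{proof}
Suppose not. Choose a normal subgroup $M$ of $G$ that has index $p$ in $[G,N]$, and replace $F$ and $G$ by $F^M$ and $G/M$. Now $[G,N]$ is central of order $p$. It is generated by some $z=\sigma\nu\sigma^{-1}\nu^{-1}$ with $\sigma\in G$ and $\nu\in N$. Let $V$ be a smooth projective $K$-model of $F$ on which $G$ acts semilinearly, and let $\zeta\in k$ be a primitive $p$th root of unity.

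The fixed locus $V^z$ is smooth of dimension less than $r$. Its conormal bundle is a sum $\NC_1\oplus\dots\oplus\NC_{p-1}$, where $z$ acts on $\NC_j$ by $\zeta^j$. Partition $V^z$ into open and closed pieces $Y$ according to the ranks $n_1,\dots,n_{p-1}$ of these bundles. Each $Y$ is $G$-stable, and the bundles $\NC_j$ on it are $G$-equivariant.

We claim that $p$ divides $\chi(Y,\EC)$, computed over $K$, for every $G$-equivariant vector bundle $\EC$ on $Y$. We may assume that $z$ acts on $\EC$ by a scalar $\zeta^a$. The element $\nu$ acts $K$-linearly on $H^i(Y,\EC)$, with eigenvalues in $k$. The semilinear bijection $\sigma$ sends its $\lambda$-eigenspace to its $\zeta^{-a}\lambda$-eigenspace. This proves the claim if $\zeta^a\ne1$. If $\zeta^a=1$, choose $j$ with $n_j>0$. Since $n_j<p$, the element $z$ acts nontrivially on $\det\NC_j$. So the polynomial
$$P(t)=\chi(Y,\EC\otimes(\det\NC_j)^t)$$
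takes values divisible by $p$ at $t=1,\dots,p-1$. Its degree is less than $p-1$, so $\sum_{t=0}^{p-1}(-1)^t\binom{p-1}{t}P(t)=0$. Hence $p$ divides $P(0)$, as claimed.

Since $H^i(V,\OC_V)=0$ for $i>0$, the holomorphic Lefschetz formula \cite{AS,Donovan}, applied over $\bar K$, reads
$$1=\sum_Y\chi(Y,\lambda_Y^{-1}),\qquad \lambda_Y=\prod_j\sum_i(-\zeta^j)^i[\wedge^i\NC_j]\in K_0(Y)\otimes\Q(\zeta).$$
We bound the denominators in $\lambda_Y^{-1}$. Write $\NC_j$ formally as a sum of line bundles $\ell$, and let $\gamma_{j,i}$ be the $i$th elementary symmetric function of the classes $\ell-1$. It is an integral combination of exterior powers of $\NC_j$. Its Chern character starts in degree at least $i$, so a product of such classes vanishes in $K_0(Y)\otimes\Q$ when the indices $i$ add up to more than $\dim Y$. We have
$$\lambda_Y=\prod_j(1-\zeta^j)^{n_j}\Bigl(1+\sum_{i\ge1}\Bigl(\frac{-\zeta^j}{1-\zeta^j}\Bigr)^i\gamma_{j,i}\Bigr).$$
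Each $1-\zeta^j$ is a unit multiple of $1-\zeta$ in $\Z[\zeta]$, and $\sum n_j+\dim Y=r$. Expanding the geometric series, we see that $\lambda_Y^{-1}$ is a combination of $G$-equivariant bundles with coefficients in $(1-\zeta)^{-r}\Z[\zeta]$. By the claim,
$$1\in p(1-\zeta)^{-r}\Z[\zeta]=(1-\zeta)^{p-1-r}\Z[\zeta].$$
This is impossible, since $p-1-r>0$.
\end{proof}

\begin{lem}\label{extend}
For every character $\xi:N\to k^*$ there are an integer $\delta$ prime to $p$ and a cocycle $G\to K^*$ that equals $\xi^\delta$ on $N$.
\end{lem}

\begin{proof}
Choose $t\in F^*$ with $\nu(t)=\xi(\nu)t$ for all $\nu\in N$. By Lemma \ref{central}, the cocycle $u(\sigma)=\sigma(t)/t$ takes its values in $F^N$. Put $K_0=K^G$. Galois descent gives $F^N=F^G\otimes_{K_0}K$. So $F^G$ is the function field of a smooth projective geometrically rationally connected $K_0$-variety $W$ of dimension $r$, and $F^N=K(W)$.

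The variety $W$ has a zero-cycle of degree prime to $p$ (cf. \cite{ELW}). Indeed, its top Todd class has degree $\chi(W,\OC_W)=1$, and the denominator of the $r$th Todd polynomial involves only primes that are at most $r+1$. By the moving lemma, there is a closed point $y\in W$ of degree $\delta$ prime to $p$ above which all the functions $u(\sigma)$ are regular and nonzero. Evaluation at $y$ gives a cocycle with values in $(K_0(y)\otimes_{K_0}K)^*$. Its norm to $K$ is the required cocycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Take $F=k(X)$ and $K=k(B)$. Choose characters $\xi_1,\dots,\xi_r$ that embed $N$ in $(k^*)^r$. They still do so after being raised to powers prime to $p$. Hence Lemmas \ref{extend} and \ref{cocycle} give an injective homomorphism $G\to\G(L_1,\dots,L_r)$.
\end{proof}

\section{Nilpotent groups of bounded rank}\label{nilpotent}

The construction in \cite{Szabo} uses a separate abelian variety for each cyclic factor of the centre. We instead embed a commutative group of rank $g+1$ in $E^g$ in such a way that {\sl every} alternating pairing on it comes from a line bundle.

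\begin{prop}\label{universal}
Let $E$ be an elliptic curve and $g\ge1$. Let $G$ be a finite group with a central subgroup $N$ of rank at most $r$ such that $H=G/N$ is commutative of rank at most $g+1$. Then $G$ embeds in some $\G(L_1,\dots,L_r)$ on $E^g$, with $N$ as the kernel of the projection to $E^g(k)$.
\end{prop}

\begin{proof}
The lattice $\Lambda$ of $E^g$ has a basis $a_1,b_1,\dots,a_g,b_g$, where $a_i,b_i$ is a fixed symplectic basis for $E$ placed in the $i$th factor. For a symmetric integral $g\times g$ matrix $S$, define an alternating form by
$$\omega_S(a_s,b_t)=S_{st},\qquad\omega_S(a_s,a_t)=\omega_S(b_s,b_t)=0.$$
Each $\omega_S$ is the class of a line bundle. Indeed, pulling back a bundle of degree one along the homomorphism $E^g\to E$ given by $v\in\Z^g$ yields $S=vv^{T}$, and these matrices generate all symmetric integral matrices.

Write $H=\bigoplus_{i=0}^g\langle h_i\rangle$, where $h_i$ has order $n_i$ and $n_0\mid n_1\mid\dots\mid n_g$. Put
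$$x_0=a_1,\qquad x_i=a_{i+1}+b_i\quad(0<i<g),\qquad x_g=b_g.$$
These vectors are part of a basis of $\Lambda$, so $h_i\mapsto x_i/n_i$ embeds $H$ in $E^g(k)$. By Lemma \ref{criterion}, it suffices to realize an arbitrary alternating pairing $\beta:H\times H\to\Q/\Z$ by a line bundle $L$ with $H\subset H(L)$.

For $i<j$ the value $\beta(h_i,h_j)$ is killed by $n_i$. So it is the class of $w_{ij}/(n_in_j)$ for some $w_{ij}\in n_j\Z$. For $1\le s\le t\le g$ put
$$S_{st}=S_{ts}=w_{s-1,t}+w_{s-2,t+1}+w_{s-3,t+2}+\cdots.$$
Here and below, entries with an index out of range are zero. The entry $S_{st}$ is divisible by $n_{\max(s,t)}$. Hence $\omega_S(x_i,\Lambda)\subset n_i\Z$ for all $i$. For $i<j$ we also have
$$\omega_S(x_i,x_j)=S_{i+1,j}-S_{i,j+1}=w_{ij}.$$
By (T3), a line bundle of class $\omega_S$ has the required properties.
\end{proof}

\begin{lem}\label{obstruction}
Let $A$ be an abelian variety of dimension $g$.
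\begin{itemize}
\item[(i)] If $G$ lies in $\Theta_r(A)$, then $[G,G]$ has rank at most $\min(r,\rho(A))$.
\item[(ii)] For infinitely many primes $p$, every $p$-group in $\Theta_r(A)$ has a normal commutative subgroup with quotient generated by $g$ elements.
\end{itemize}
\end{lem}

\begin{proof}
Let $G\subset\G(L_1,\dots,L_r)$, and let $H$ be its image in $A(k)$. The group $[G,G]$ lies in $(k^*)^r$. Composition with the commutator identifies its character group with the group of pairings on $H$ generated by the $e^{L_i}$. By (T1), the latter is a quotient of a subgroup of $\NS(A)\cong\Z^{\rho(A)}$. This proves (i).

All the forms $\omega_L$ have Hodge type $(1,1)$. So $\Lambda\otimes\C$ has a $g$-dimensional subspace that is isotropic for all of them. Such subspaces form a closed subscheme of a Grassmannian, defined over $\Q$. It therefore has a point over a number field, and so over $\Q_p$ for infinitely many $p$. Take such a $p$ and such a subspace of $\Lambda\otimes\Q_p$, and let $D$ be its image in
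$$A[p^\infty]=(\Lambda\otimes\Q_p)/(\Lambda\otimes\Z_p).$$
Suppose that $G$ is a $p$-group. By (T3), all the $e^{L_i}$ are trivial on $H\cap D$. So the preimage of $H\cap D$ in $G$ is commutative. The quotient by it embeds in $A[p^\infty]/D\cong(\Q_p/\Z_p)^g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
Both embeddings follow from Proposition \ref{universal} with $N=[G,G]$ and $g=m-1$, together with Theorem \ref{product}(i). In case (ii), $N$ is generated by the $m(m-1)/2$ commutators of the generators.

For the lower bound in (i), let $p$ be an odd prime, $q=p^m$ and $M=(\Z/p^2\Z)^m$. Identify $M/pM$ with $\F_q$. Write $\bar x$ for the class of $x\in M$, and $\iota:\F_q\to pM$ for the isomorphism induced by multiplication by $p$. The rule
$$x*y=x+y+\iota(\bar x\bar y^p)$$
makes $M$ into a group $G_p$ in which $pM$ is central. The $p$th power of $x$ is $px$, and
$$[x,y]=\iota(\bar x\bar y^p-\bar x^p\bar y).$$
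We need three properties of this group of class two.

First, $G_p$ has rank at most $m$. Suppose that a subgroup has an $s$-dimensional image in $\F_q$, and choose $s$ of its elements that lift a basis. Their $p$th powers span an $s$-dimensional subspace of $pM$, so at most $m-s$ further generators are needed.

Second, $x$ and $y$ commute only if $\bar x$ and $\bar y$ are linearly dependent over $\F_p$. So the quotient by a normal commutative subgroup needs at least $m-1$ generators.

Third, $[G_p,G_p]=pM$. Indeed, suppose that $\mathrm{Tr}_{\F_q/\F_p}(c(uv^p-u^pv))=0$ for all $u,v\in\F_q$. The nondegeneracy of the trace form gives $cv^p=(cv)^{1/p}$, that is, $c^pv^{p^2}=cv$ for all $v$. Since $q>p^2$, this forces $c=0$.

If $G_p$ embeds in $\Bir(X)$ and $p>C$, then $G_p$ lies in $\Theta_{r_X}(A_X)$ by Theorem \ref{main}(a). Choosing $p$ as in Lemma \ref{obstruction}, we get the three inequalities in (i).

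For (ii), use instead the free group of class two and odd exponent $p$ on $m$ generators. Its abelianization is $\F_p^m$, its commutator subgroup is $\wedge^2\F_p^m$, and its commutator map is the exterior product. The same argument gives $\dim A_X\ge m-1$ and $r_X\ge m(m-1)/2$.
\end{proof}

\section{An example}\label{example}

We show that the normal subgroup in Theorems \ref{product}(ii) and \ref{main}(a), and the isogeny in Theorem \ref{main}(b), cannot be omitted. Let $E_1$ and $E_2$ be non-isogenous elliptic curves. Let $\Delta$ be the graph of an isomorphism $E_1[2]\cong E_2[2]$, and put $A=(E_1\times E_2)/\Delta$. Both curves embed in $A$, and $E_1[2]=E_2[2]$ there.

\begin{prop}
For every $j\ge0$ there is a finite subgroup of $\Bir(A\times\P^3)$ that has no subgroup of index at most $2^j$ in $\Theta_3(A)$.
\end{prop}

\begin{proof}
For $s>c\ge1$ consider the group
$$P(s,c)=\langle x,y\mid x^{2^s}=y^{2^s}=[x,y]^{2^{s-c}}=1,\ [x,y]\text{ central}\rangle.$$
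Put $G(s,c)=P(s,c)\times P(s,c)$, with generators $x_1,x_2$ in the first factor and $x_3,x_4$ in the second. The elements $x_i^{2^{s-1}}$ generate a central subgroup $\Omega\cong(\Z/2\Z)^4$ that meets the commutator subgroup trivially.

We first embed $G(s,1)$ in $\Bir(A\times\P^3)$. By Proposition \ref{universal}, $P(s,1)$ acts faithfully on a line bundle $M_i$ over $E_i$, with its abelianization acting on $E_i$ as $E_i[2^s]$. So $\Delta$ lifts to a subgroup of $\Omega$. Let $\Delta$ also act faithfully on $\P^1$. Then $G(s,1)$, acting on the first two factors, acts faithfully on
$$X=(M_1\times M_2\times\P^1)/\Delta.$$
This variety is a vector bundle of rank two over $(E_1\times E_2\times\P^1)/\Delta$. The latter is the pullback to $A$ of the conic bundle $(E_1\times\P^1)/\Delta\to E_1/E_1[2]$, which is birationally trivial by Tsen's theorem. So $X$ is birational to $A\times\P^3$.

A subgroup of index at most $2^j$ in $G(s,1)$ contains all the elements $x_i^{2^j}$. For large $s$ these generate a copy of $G(s-j,j+1)$. It therefore suffices to prove that $G=G(s,c)$ is not in $\Theta_3(A)$ when $s\ge2c+3$.

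Suppose that $G\subset\G(L_1,L_2,L_3)$, and let $\pi:G\to A(k)$ be the projection. Let $\Lambda_1,\Lambda_2,\Lambda$ be the lattices of $E_1,E_2,A$, tensored with $\Z_2$. Then $2\Lambda\subset\Lambda_1\oplus\Lambda_2\subset\Lambda$. Since the curves are not isogenous, every $\omega_L$ is a combination of the unimodular forms $\omega_1$ on $\Lambda_1$ and $\omega_2$ on $\Lambda_2$. Write $\pi(x_i)=u_i/2^{s+1}$ with $u_i\in2\Lambda$.

Every character of $[G,G]$ is realized by the pairing of a tensor product $L$ of powers of the $L_i$. Take the character that sends $[x_1,x_2]$ to $2^{c-s}\in\Q/\Z$ and $[x_3,x_4]$ to $0$, and put $\eta=\omega_L/2^{s+c+2}$. By (T3),
$$\eta(u_i,\Lambda)\subset2^{-c-1}\Z_2,\qquad\eta(u_1,u_2)\equiv1\pmod{2^{s-c}},$$
and $\eta$ vanishes modulo $2^{s-c}$ on the other pairs of the $u_i$. Exchanging the two factors of $G$ gives a second form $\eta'$. The sum $\eta+\eta'$ is unimodular on $U=\sum\Z_2u_i$, and it follows that $2^{c+1}\Lambda\subset U$. Therefore
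$$\eta(u_i,\Lambda)\subset2^{s-2c-1}\Z_2\subset4\Z_2\qquad(i=3,4).$$

Write $\eta=\alpha_1\omega_1+\alpha_2\omega_2$. Since $\eta(u_1,u_2)$ is a unit, some $\alpha_l$ is not in $2\Z_2$. So the $\Lambda_l$-components of $u_3$ and $u_4$ are divisible by $4$. For $i=3,4$ the $2$-torsion point $\pi(x_i^{2^{s-1}})=u_i/4$ thus lies on the other curve $E_{3-l}$, and hence in $E_1[2]=E_2[2]$. Using $\eta'$, we get the same conclusion for $i=1,2$. So $\pi(\Omega)$ has rank at most two, and $\Omega\cap\ker\pi$ has rank at least two. Then $\ker\pi$ contains the group $(\Omega\cap\ker\pi)\times[G,G]$ of rank at least four. This contradicts $\ker\pi\subset(k^*)^3$.
\end{proof}

\end{document}
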